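\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\d}{\,\mathrm{d}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}

\title{Saddle Solutions of the Allen--Cahn Equation with Polygonal Symmetry:
Nondegeneracy and Morse Index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For each $k\ge2$, the planar Allen--Cahn equation has a saddle solution whose zero set consists of
$k$ lines meeting at equal angles. We prove that this solution is nondegenerate for every $k$: the
linearized equation has no nonzero solution that decays at infinity. For the standard quartic
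potential this was known only for $k=2$. For that potential we also show that the Morse index is
$(\gamma+o(1))k^2$, where $\gamma$ is an explicit integral and $0.417<\gamma<0.493$. Hence the index
formula $k(k-1)/2$ of the elliptic sine-Gordon equation fails. Finally, we give a lower bound for the
index of an arbitrary multiple-end solution. It is quadratic in the number of ends unless most of
the ends are almost parallel.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The Allen--Cahn equation $\Delta u=W'(u)$, with $W$ a double-well potential, is the basic model for a
diffuse interface between two phases. Its entire solutions in the plane describe the points where
several interfaces meet. The solutions with $2k$ ends look like $2k$ straight interfaces far from
the origin, and every nonconstant solution of finite Morse index is of this kind \cite{WW}. This
paper concerns the most symmetric among them.

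In \cite{DFP}, the authors construct the saddle solution $u_2$, which vanishes on two perpendicular
lines. Its spectrum is studied in \cite{Sch}, where it is shown to be unstable. In \cite{ACM}, the
authors construct a saddle solution $u_k$ for each $k$. It vanishes on the $k$ long diagonals of a
regular $2k$-gon and changes sign across each of them. Other $2k$-ended solutions have been obtained
by perturbation, from almost parallel interfaces in \cite{dPKPW} and from distant pairwise
crossings in \cite{KLPW}.

In \cite{dPKP}, the authors show that the set of $2k$-ended solutions is a manifold of dimension $2k$
near every solution that is \emph{nondegenerate}, in the sense that the linearized operator has no
decaying kernel. Outside perturbative regimes this hypothesis is hard to check. It is verified for
$u_2$ in \cite{KL}, and for all four-ended solutions in \cite{KLP}. Four-ended solutions are monotone
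in half-planes, and this fails for $u_k$ when $k\ge3$. In \cite{LW}, the authors use integrability to
treat the elliptic sine-Gordon equation. For that one potential, all $2k$-ended solutions are
nondegenerate and have Morse index $k(k-1)/2$, the number of crossings of $k$ generic lines. For the
standard potential $W=(1-u^2)^2/4$, the nondegeneracy of $u_k$ has to our knowledge remained open for
every $k\ge3$. Its index is known to be finite \cite{KLP} and at least $k-1$ \cite{Man}.

We prove that $u_k$ is nondegenerate for every $k$ and every even, analytic double-well potential
(Theorem~\ref{th:nondeg}). Our starting point is the method used in \cite{CMS} for order
reconstruction in nematic squares. There, a critical point is built by reflecting a positive
solution on a fundamental domain, and its monotonicity follows from comparison with translates, as in
\cite{DFP}. A Hardy-type substitution then shows that the second variation is positive on
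perturbations that vanish on the mirror lines. In Section~\ref{sec:saddle} and
Lemma~\ref{lem:hardy}, we apply this method to two overlapping sectors. One is bounded by nodal rays
of $u_k$ and the other by their bisectors.

By itself, this controls only three symmetry classes of perturbations, and the second variation has
many negative directions in the others. The new step, in Section~\ref{sec:nondeg}, treats all the
classes at once. Positivity on the two sectors forces nodal domains to run from a nodal ray to the
next bisector and back. In the plane they cannot cross one another. We deduce that a decaying element
of the kernel would have constant sign far out along an end, which a barrier rules out. The idea of
counting sign changes through non-crossing paths comes from classical oscillation theory
\cite{GK,KM}.

In Section~\ref{sec:index}, we fix the standard potential and study the Morse index. We find the
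limit of $\ind(u_k)/k^2$ and show that it is less than $1/2$ (Theorem~\ref{th:weyl}). A further
Hardy substitution gives $\ind(u)\ge c\sum_{i<j}|e_i\wedge e_j|$ for any solution whose ends have
directions $e_1,\dots,e_{2k}$ (Theorem~\ref{th:area}). When the ends are spread out, this improves
the linear bound of \cite{Man} to a quadratic one.

\section{Preliminaries}
\label{sec:prelim}

We assume that $W$ is real-analytic and even, and that
\begin{equation}\label{eq:W}
W(1)=W'(1)=0,\qquad W'<0\ \text{ on }(0,1),\qquad W''(0)<0<W''(1).
\end{equation}
We study
\begin{equation}\label{AC}\tag{AC}
\Delta u=W'(u),\qquad |u|<1\qquad\text{in }\R^2 .
\end{equation}
We write $(x,y)$ for Cartesian and $(r,\theta)$ for polar coordinates. Unless stated otherwise, $c$
and $C$ are positive constants that depend only on $W$. Let $g$ be the odd, increasing solution of
$g''=W'(g)$ with $g(\pm\infty)=\pm1$. For $y\ge0$ we have $g''\le0$ and $1-g+g'+|g''|\le Ce^{-cy}$.

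The linearized operator and the second variation at a solution $u$ are
\[
L:=-\Delta+W''(u),\qquad Q[\eta]:=\int_{\R^2}|\nabla\eta|^2+W''(u)\eta^2 .
\]
The Morse index $\ind(u)$ is the supremum of the dimensions of the subspaces of $C_c^\infty(\R^2)$
on which $Q$ is negative definite. We set
\[
\K:=\{\varphi\in C^2(\R^2)\colon L\varphi=0,\ \varphi\to0\text{ at infinity}\}
\]
and call $u$ \emph{nondegenerate} if $\K=\{0\}$. By elliptic estimates, $\K$ contains the $L^2$ kernel
of $L$. Both $u$ and the elements of $\K$ are real-analytic. If $\zeta$ is smooth and positive on an
open set $G$, integration by parts gives the Hardy identity
\begin{equation}\label{eq:hardy}
Q[\eta]=\int_G\zeta^2\Big|\nabla\frac{\eta}{\zeta}\Big|^2+\frac{L\zeta}{\zeta}\,\eta^2
\qquad\text{for }\eta\in C_c^\infty(G).
\end{equation}

Let $G\ne\R^2$ be a convex open set and fix $\Lambda>\max_{[0,1]}|W''|$. Put $U_0:=1$, and let
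$U_{n+1}$ be the bounded solution of
\begin{equation}\label{eq:iter}
(-\Delta+\Lambda)U_{n+1}=\Lambda U_n-W'(U_n)\ \text{ in }G,\qquad U_{n+1}=0\ \text{ on }\partial G .
\end{equation}
The right-hand side is increasing in $U_n$, and $-\Delta+\Lambda$ satisfies the maximum principle for
bounded functions. Hence $U_n$ decreases to a solution $U_G$ of $\Delta U=W'(U)$ that vanishes on
$\partial G$. It lies above every subsolution with values in $[0,1]$ and zero boundary data. The
construction commutes with isometries, and
\begin{equation}\label{eq:mono}
G\subseteq G'\quad\Longrightarrow\quad U_G\le U_{G'}\ \text{ in }G .
\end{equation}
Suppose that $G$ contains a bounded domain whose first Dirichlet eigenvalue is less than $|W''(0)|$.
Then a small multiple of the eigenfunction is a subsolution, so $0<U_G<1$ in $G$.

\begin{lemma}\label{lem:exhaust}
We have $U_{\{y>0\}}=g(y)$. As $R\to\infty$, $U_{B_R}\to1$ and $U_{B_R\cap\{y>0\}}\to g(y)$, uniformly
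on bounded sets.
\end{lemma}

\begin{proof}
By \eqref{eq:mono}, both families increase to positive solutions. A translate of a disc lies in a
larger disc centred at the origin. Thus the first limit is translation invariant, and equals $1$ by
\eqref{eq:W}. In the same way, the second limit depends only on $y$, and so does $U_{\{y>0\}}$. A
solution of $v''=W'(v)$ with $v(0)=0$ and $0<v\le1$ on $(0,\infty)$ is concave. It therefore
increases to $1$ and equals $g$.
\end{proof}

\section{The Saddle Solution}
\label{sec:saddle}

Fix $k\ge2$ and set $\alpha:=\pi/(2k)$, so that $\tan\alpha\ge\sin\alpha\ge1/k$. We use the open
sectors
\[
\Sigma:=\{0<\theta<2\alpha\},\qquad \Sigma^*:=\{|\theta|<\alpha\},\qquad S:=\Sigma\cap\Sigma^*,
\]
and the closed rays $A:=\{\theta=0\}$, $B:=\{\theta=\alpha\}$ and $A':=\{\theta=2\alpha\}$. Thus
$\partial S=A\cup B$, the ray $B$ bisects $\Sigma$, and the ray $A$ bisects $\Sigma^*$.

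The \emph{saddle solution} $u=u_k$ is the extension of $U_\Sigma$ by successive odd reflections. It is
bounded, so the singularity at the origin is removable and $u$ solves \eqref{AC}. It is odd across $A$
and even across $B$. Positive solutions with values in $(0,1)$ and zero boundary data are unique in
Lipschitz epigraphs \cite{BCN1}. Hence $u_k$ is the only solution of \eqref{AC} with the sign of
$\sin k\theta$, and it agrees with the solutions of \cite{DFP,ACM}.

\begin{lemma}\label{lem:monotone}
Let $e:=(\cos\alpha,\sin\alpha)$. The functions $\partial_eu$ and $\partial_\theta u$ solve
$L\zeta=0$, and
\[
\partial_eu>0\ \text{ in }\Sigma,\qquad \partial_\theta u>0\ \text{ in }\Sigma^* .
\]
\end{lemma}

\begin{proof}
The first claim follows by differentiating \eqref{AC}. Since $\Sigma+te\subseteq\Sigma$ for $t>0$,
\eqref{eq:mono} gives $\partial_eu\ge0$ in $\Sigma$.

Fix $\theta_0\in(0,\alpha)$. For the iterates \eqref{eq:iter} on $\Sigma$, the difference
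$U_n(r,2\theta_0-\theta)-U_n(r,\theta)$ is nonnegative on the boundary of $\{0<\theta<\theta_0\}$. By
induction and the maximum principle, it is nonnegative inside. Hence $\partial_\theta u\ge0$ in $S$,
and also in $\Sigma^*$ because $\partial_\theta u$ is even across $A$.

Neither derivative vanishes identically, as $u=0$ on $A$ and $u>0$ in $\Sigma$. The strong maximum
principle gives the strict inequalities.
\end{proof}

\begin{lemma}\label{lem:asym}
There are $c_0,C>0$, independent of $k$, such that $|u(x,y)-g(y)|\le Ce^{-c_0x/k}$ in $\Sigma^*$.
\end{lemma}

\begin{proof}
By \eqref{eq:mono}, $d:=g(y)-u\ge0$ in $\Sigma$. If $P\in\Sigma$ and $R\le\dist(P,A')$, then
$B_R(P)\cap\{y>0\}\subseteq\Sigma$. We apply Lemma~\ref{lem:exhaust}, with a disc if $y(P)$ is large and
with a half-disc otherwise. It shows that $d(P)\to0$ as $\dist(P,A')\to\infty$, uniformly in $k$.

Put $z(y):=1+M_1g'(y)(1-e^{-y})$. Since $g''\le0$, a large constant $M_1$ gives
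\[
-z''+W''(g)z\ge W''(g)+M_1g'e^{-y}\ge c,\qquad 1\le z\le C\qquad\text{for }y\ge0 .
\]
We have $-\Delta d+Vd=0$ with $|V-W''(g)|\le Cd$. So there is $R_0$, independent of $k$, such that
$F:=d/z$ satisfies
\[
-\Delta F-2(z'/z)\,\partial_yF+cF\le0\qquad\text{where }\dist(\cdot,A')>R_0 .
\]
Moreover $F\le1$, and $F=0$ on $A$. Let $P=(x_0,y_0)$ with $R:=\dist(P,A')-R_0>0$. For a small fixed
$\mu>0$, the function
\[
\frac{\cosh\mu(x-x_0)+\cosh\mu(y-y_0)}{\cosh(\mu R/\sqrt2)}
\]
is a supersolution in $B_R(P)\cap\{y>0\}$ and is at least $1$ on $\partial B_R(P)$. Hence
$d(P)\le Ce^{-cR}$. In $S$ we have $\dist(\cdot,A')\ge r\sin\alpha\ge x/k$, and the lemma follows by
oddness.
\end{proof}

In particular, $u_k$ is a $2k$-ended solution, and $\nabla u\to(0,g'(0))$ along $A$. We decrease $c_0$
so that $g'+|g''|\le Ce^{-c_0|y|}$, and we construct barriers along the end $A$.

Let $m:=W''(1)$ and $\delta:=\min\{c_0,\sqrt m\}/(2k)$. Choose $M_0>0$ with $M_0g'+W''(g)\ge m/2$ on
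$\R$, and set $M:=M_0/\delta^2$. We define
\begin{equation}\label{eq:barriers}
\xi:=\big(1-Mg'(y)\big)e^{-\delta x},\qquad
w:=g'(y)+\xi,\qquad w_+:=xg'(y)+\xi,\qquad w_-:=g'(y)-\xi .
\end{equation}
These functions are even in $y$. We write $\nu$ for the outer normal to $\Sigma^*$.

\begin{lemma}\label{lem:barriers}
There is $C_1>0$, independent of $k$, such that the following hold at the points of
$\overline{\Sigma^*}$ with $x\ge X_k:=C_1k\log k$.
\begin{itemize}
\item[(i)] $Me^{-\delta x}\le\frac12$, and hence $w\ge\frac12g'$, $w_+\ge(x-\frac12)g'>0$ and
$w_-\le\frac32g'$.
\item[(ii)] $Lw>0$, $Lw_+>0$ and $Lw_-<0$.
\item[(iii)] On $\partial\Sigma^*$, $\partial_\nu w>0$ and $w_-<0$.
\end{itemize}
\end{lemma}

\begin{proof}
By taking $C_1$ large, we make $(x+k^2)e^{-\delta x}$ as small as we wish for $x\ge X_k$, uniformly
in $k$. Since $M\le Ck^2$, this gives (i).

The operator $L_0:=-\Delta+W''(g(y))$ annihilates $g'$ and $xg'$, and
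\[
L_0\xi=\big(W''(g)-\delta^2+M_0g'\big)e^{-\delta x}\ge\tfrac m4e^{-\delta x}.
\]
By Lemma~\ref{lem:asym}, applying $L-L_0$ to $w$ or $w_\pm$ gives $O(xe^{-2\delta x})$. This proves (ii).

On $B$ we have $y\ge x/k$, so $g'+|g''|\le Ce^{-2\delta x}$. Thus $w_-<0$ and $Mg'\le\frac12$ there.
Since $\nu=(-\sin\alpha,\cos\alpha)$ on $B$,
\[
\partial_\nu w=\delta\sin\alpha\,(1-Mg')e^{-\delta x}+\cos\alpha\,(1-Me^{-\delta x})g''
\ge ck^{-2}e^{-\delta x}-Ce^{-2\delta x}>0 .
\]
The other side of $\Sigma^*$ follows by symmetry.
\end{proof}

\section{Nondegeneracy of the Saddle Solution}
\label{sec:nondeg}

This section contains the proof of our main result.

\begin{theorem}\label{th:nondeg}
Let $W$ be real-analytic and even, and satisfy \eqref{eq:W}. For every $k\ge2$, the saddle solution
$u_k$ is nondegenerate. That is, if
\[
\Delta\varphi=W''(u_k)\,\varphi\ \text{ in }\R^2\qquad\text{and}\qquad\varphi\to0\ \text{ at infinity},
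\]
then $\varphi\equiv0$.
\end{theorem}

We begin with the Hardy substitution. The cut-off argument is that of \cite{BCN2}.

\begin{lemma}\label{lem:hardy}
Let $G$ be $\Sigma$ or $\Sigma^*$, and let $\varphi\in\K$. Then no connected component of
$\{\varphi\ne0\}$ is contained in $G$. In particular, if $\varphi=0$ on $\partial G$, then
$\varphi\equiv0$.
\end{lemma}

\begin{proof}
Let $\zeta$ be the positive solution of $L\zeta=0$ on $G$ given by Lemma~\ref{lem:monotone}. By
\eqref{eq:hardy}, density and Fatou's lemma,
\[
Q[\eta]\ge\int_G\zeta^2|\nabla(\eta/\zeta)|^2\qquad\text{for all }\eta\in H^1_0(G).
\]
Suppose that a component $\Omega$ lies in $G$, and put $\varphi_\Omega:=\varphi\mathbf 1_\Omega$. Take
compactly supported logarithmic cut-offs $\chi_R$, equal to $1$ on $B_R$, with
$\int|\nabla\chi_R|^2\to0$. Then $\chi_R\varphi_\Omega\in H^1_0(G)$. Testing $L\varphi=0$ with
$\chi_R^2\varphi_\Omega$, we obtain
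\[
Q[\chi_R\varphi_\Omega]=\int\varphi_\Omega^2|\nabla\chi_R|^2\to0 .
\]
Hence $\varphi_\Omega$ is a nonzero constant multiple of $\zeta$ on $G$. This is impossible, because
$\zeta$ does not decay along $A\subset\overline G$. Indeed, $\partial_eu\to g'(0)\sin\alpha$ and
$\partial_\theta u\to\infty$ there.

If $\varphi=0$ on $\partial G$, every component that meets $G$ lies in $G$. So $\varphi=0$ in $G$, and
$\varphi\equiv0$ by analyticity.
\end{proof}

The next lemma reduces all the symmetry classes to one coupled problem on $S$.

\begin{lemma}\label{lem:pair}
If $\K\ne\{0\}$, there are nonzero $p,q\in\K$ and $\kappa\in(0,1]$ such that $p$ is even across $A$,
$q$ is even across $B$, and
\begin{equation}\label{eq:pq}
q=\kappa p\ \text{ on }A,\qquad p=\kappa q\ \text{ on }B .
\end{equation}
\end{lemma}

\begin{proof}
The reflections across $A$ and $B$ preserve $W''(u)$ and generate a finite group. So $\K$ contains
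a nonzero, finite-dimensional invariant subspace $E$. We give $E$ an invariant inner product. The maps
$P_A,P_B\colon E\to E$ that take the even part across $A$ and across $B$ are then orthogonal
projections. Note that $P_A\varphi=\varphi$ on $A$ and $P_B\varphi=\varphi$ on $B$.

Suppose that $P_AP_B=0$. For $\varphi\in E$, the function $P_B\varphi$ vanishes on $A$ and is even across
$B$. It therefore vanishes on $\partial\Sigma$, and is zero by Lemma~\ref{lem:hardy}. Thus every element
of $E$ vanishes on $B$ and, by invariance, on $\partial\Sigma^*$. Lemma~\ref{lem:hardy} now gives
$E=\{0\}$, a contradiction.

Hence $P_AP_BP_A=(P_AP_B)(P_AP_B)^*$ has an eigenvalue $\kappa^2$ with $\kappa\in(0,1]$. Let $p$ be an
eigenvector and set $q:=P_Bp/\kappa$. Then $P_Ap=p$, $P_Bq=q$, $P_Aq=\kappa p$ and $P_Bp=\kappa q$.
Restricting the last two identities to $A$ and to $B$ gives \eqref{eq:pq}.
\end{proof}

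For the rest of the proof, we suppose that $\K\ne\{0\}$ and fix $p$, $q$, $\kappa$ as above. If $p$
vanished on all of $A$, then $q$ would vanish on $\partial\Sigma$, against Lemma~\ref{lem:hardy}.
Similarly, $q\not\equiv0$ on $B$. By analyticity, $p|_A$ and $q|_B$ have finitely many zeros in each
bounded set.

We cut $A$ at the points, other than the origin, where $p|_A$ changes sign. This gives consecutive
closed intervals $I_1,I_2,\dots$, numbered from the origin. There may be finitely or infinitely many.
The sign changes of $q|_B$ cut $B$ into intervals $J_1,J_2,\dots$ in the same way. By \eqref{eq:pq},
$p$ and $q$ have the same sign at each point of $\partial S$.

The set $\overline S\cup\{\infty\}$ is a closed topological disc. We shall use the fact that two paths
in a disc must meet if their endpoints interlace on the boundary.

\begin{lemma}\label{lem:paths}
\begin{itemize}
\item[(i)] Every point of $\overline S\cap\{p\ne0\}$ can be joined to $B$ by a path in this set. If
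such a path starts in $I_n$, it ends in some $J_l$ with $l\ge n$.
\item[(ii)] Every point of $\overline S\cap\{q\ne0\}$ can be joined to $A$ by a path in this set. If
such a path starts in $J_n$, it ends in some $I_l$ with $l\ge n$.
\end{itemize}
In particular, the families $(I_n)$ and $(J_n)$ have the same cardinality.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:hardy}, the given point can be joined to $\partial\Sigma^*$ within $\{p\ne0\}$. We
stop the path when it first reaches $\partial\Sigma^*$ and fold it across $A$. As $p$ is even, we obtain a
path in $\overline S\cap\{p\ne0\}$ that ends on $B$.

Now let a path run from $s_n\in I_n$ to $t_n\in B$. For each $i<n$, choose $s_i\in I_i$ with
$p(s_i)\ne0$, and a path from $s_i$ to a point $t_i\in B$ as above. Consecutive paths carry opposite
signs of $p$, so they are disjoint. Since $|s_i|<|s_{i+1}|$, this forces $|t_i|<|t_{i+1}|$. Hence $q|_B$
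changes sign at least $n-1$ times before $t_n$, which proves (i). The proof of (ii) is the same, with
$\Sigma$ in place of $\Sigma^*$.
\end{proof}

\begin{lemma}\label{lem:finite}
The families $(I_n)$ and $(J_n)$ are finite.
\end{lemma}

\begin{proof}
Suppose that both are infinite. Then all the intervals are bounded and they tend to infinity.

Let $\Omega$ be a component of $\overline S\cap\{p\ne0\}$ that meets some $I_n$. It is disjoint from a
path $\Gamma$ that joins $I_{n+1}$ to $B$ and carries the opposite sign. If $\Omega$ had a point outside
a disc $B_R\supset\Gamma$, we could join $I_n$ to $\infty$ in $\overline S$ without meeting $\Gamma$.
This is impossible, so $\Omega$ is bounded.

By analyticity, only finitely many components meet the segment $\overline S\cap\{x=X_k\}$. Each of them
meets finitely many $I_n$, by what we have just shown. So there is $n_0$ such that, for $n\ge n_0$, all
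the components that meet $I_n$ are bounded and lie in $\{x>X_k\}$. Increasing $n_0$, we have the same
for the components of $\overline S\cap\{q\ne0\}$ that meet $J_n$. For $n\ge n_0$, set
\[
a_n:=\max_{I_n}\frac{|p|}{w}>0,\qquad b_n:=\max_{J_n}\frac{|q|}{w}>0 .
\]

Let $\Omega$ be the component of $\overline S\cap\{p\ne0\}$ that contains a point where $a_n$ is
attained. On $\Omega$, the function $F:=|p|/w$ satisfies
\begin{equation}\label{eq:F}
\Delta F+2\,\frac{\nabla w}{w}\cdot\nabla F=\frac{Lw}{w}\,F>0 .
\end{equation}
It vanishes on $\overline\Omega\setminus\Omega$, so it attains its maximum at some $P\in\Omega$. By
\eqref{eq:F}, no maximum point lies in $S$. None lies on $A$ either, because $F$ is even in $y$ and
\eqref{eq:F} holds across $A$. Hence $P\in B$ and $a_n<F(P)$. By Lemma~\ref{lem:paths}, $P\in J_l$ for
some $l\ge n$. Then \eqref{eq:pq} gives $a_n<\kappa b_l\le b_l$.

We repeat the argument with $F:=|q|/w$, starting from a point where $b_l$ is attained. Again no maximum
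point lies in $S$. None lies on $B$, because $\partial_\nu q=0$ there and so
$\partial_\nu F=-F\,\partial_\nu w/w<0$. The maximum is therefore attained on $A$, and we get
$b_l<a_j$ for some $j\ge l$.

Thus for each $n\ge n_0$ there is $j\ge n$ with $a_j>a_n$. However, $a_n\to0$, because $p$ decays and
$w\ge g'(0)/2$ on $A\cap\{x\ge X_k\}$. So $(a_n)_{n\ge n_0}$ has a largest term, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:nondeg}]
By Lemmas~\ref{lem:paths} and~\ref{lem:finite}, both families have the same finite cardinality $N$.
Replacing $(p,q)$ by $(-p,-q)$ if necessary, we may assume that $p\ge0$ on $I_N$. By
Lemma~\ref{lem:paths}, a path $\Gamma$ in $\overline S\cap\{p>0\}$ joins $I_N$ to $J_N$. In particular,
$p\ge0$ on $J_N$.

Choose $R$ with $\Gamma\subset B_R$. We claim that $p\ge0$ in $\overline S\setminus B_R$. Otherwise, a
point of this set could be joined to $B$ within $\overline S\cap\{p<0\}$, and the endpoint would lie
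before $J_N$. Adding a radial half-line, we would obtain a path from $B\setminus J_N$ to $\infty$ that
avoids $\Gamma$. This is impossible, and the claim follows.

By evenness and the strong maximum principle, $p>0$ in $\Sigma^*\cap\{r>R\}$. The zeros of $p|_B$ are
isolated. So we can fix $x_0>\max\{R,X_k\}$ such that $p>0$ on the closed segment
$\overline{\Sigma^*}\cap\{x=x_0\}$. Choose $\varepsilon>0$ with $\varepsilon w_-\le p$ on this segment,
and consider
\[
F:=\frac{\varepsilon w_--p}{w_+}\qquad\text{on }\Sigma^*\cap\{x>x_0\}.
\]
By Lemma~\ref{lem:barriers}, $F\le0$ on the boundary of this region and $F\le C\varepsilon/x$ inside.
If $F$ were positive somewhere, it would have a positive interior maximum. At that point,
\[
0>L(\varepsilon w_--p)=F\,Lw_+-w_+\Delta F>0,
\]
which is absurd. Hence $p\ge\varepsilon w_-$ in the whole region. But $w_-(x,0)\to g'(0)>0$ as
$x\to\infty$, whereas $p$ decays. This contradiction shows that $\K=\{0\}$.
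\end{proof}

The main theorem of \cite{dPKP} states that the set of $2k$-ended solutions is a smooth manifold of
dimension $2k$ near any solution whose linearization has no exponentially decaying kernel. We obtain
the following.

\begin{corollary}\label{cor:moduli}
For every $k\ge2$, the $2k$-ended solutions near $u_k$ form a smooth manifold of dimension $2k$. Up to
rigid motions, $u_k$ belongs to a $(2k-3)$-parameter family of entire solutions.
\end{corollary}

\section{The Morse Index for $W=(1-u^2)^2/4$}
\label{sec:index}

Throughout this section, $W(u)=(1-u^2)^2/4$, so that $W''(u)=3u^2-1\ge-1$.

\subsection{A Weyl law for the saddle solution}
\label{sec:weyl}

Let $v$ solve $v''=v^3-v$ on $(0,T)$, with $0<v<1$ and $v(0)=v(T)=0$. Put $\psi:=1-v^2$ and
$t:=\min\psi\in(0,1)$. Then $2(v')^2=\psi^2-t^2$, and so
\begin{equation}\label{eq:T}
T=2\sqrt2\int_0^{\sqrt{1-t}}\frac{\d v}{\sqrt{(1-v^2)^2-t^2}}
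=2\sqrt2\int_0^{\pi/2}\frac{\d\vartheta}{\sqrt{\cos^2\vartheta+t(1+\sin^2\vartheta)}} .
\end{equation}
As $t$ increases from $0$ to $1$, $T$ decreases strictly from $\infty$ to $\pi$. So there is exactly one
such solution $v_T$ for $T>\pi$, and none for $T\le\pi$. In the latter case we set $v_T:=0$. We extend
$v_T$ to $\R$ by odd reflections. The operator
\[
H_T:=-\frac{\mathrm d^2}{\mathrm dy^2}+3v_T^2-1
\]
has a $T$-periodic potential. For $\beta\in[0,\pi]$, let $E_T(\beta)$ be its lowest eigenvalue under the
condition $f(y+T)=e^{i\beta}f(y)$.

\begin{theorem}\label{th:weyl}
The saddle solutions satisfy
\[
\lim_{k\to\infty}\frac{\ind(u_k)}{k^2}=\gamma
:=\frac14+\frac{2}{\pi^3}\int_\pi^\infty\!\!\int_0^\pi\sqrt{-E_T(\beta)}\d\beta\d T,
\]
and $0.417<\gamma<0.493$. In particular, $\ind(u_k)<k(k-1)/2$ for all large $k$.
\end{theorem}

We first describe the negative spectrum of $H_T$, using standard Floquet theory
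\cite[Section~XIII.16]{RS}.

\begin{lemma}\label{lem:band}
Let $T>\pi$, and let $\omega\in(0,1)$ solve $\omega^4+2\omega^2=3t^2$. The spectrum of $H_T$ in
$(-\infty,0]$ is exactly the first band $\{E_T(\beta)\colon0\le\beta\le\pi\}$, and
\begin{equation}\label{eq:band}
\omega^2\cos^2(\beta/2)\le-E_T(\beta)\le\omega^2\big(1-\beta^2/\pi^2\big).
\end{equation}
\end{lemma}

\begin{proof}
By symmetry, the antiperiodic problem splits into two mixed problems on $(0,T/2)$. With a Neumann
condition at $0$ and a Dirichlet condition at $T/2$, the ground state is $v_T'$ and its eigenvalue is $0$.
With the conditions exchanged, the spectrum is positive, because $H_Tv_T=2v_T^3>0$. Hence $E_T(\pi)=0$,
and the second band starts above $0$.

We compute $H_T\psi=-t^2$ and $H_T1=2-3\psi$. So $\chi:=\psi+\omega^2/3>0$ satisfies
$H_T\chi=-\omega^2\chi$, and the Hardy substitution gives
\begin{equation}\label{eq:ray}
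E_T(\beta)+\omega^2=\min\bigg\{\frac{\int_0^T\chi^2|f'|^2}{\int_0^T\chi^2|f|^2}\colon
f(T)=e^{i\beta}f(0)\bigg\}.
\end{equation}

For $0<\beta<\pi$, the real and imaginary parts of a minimizer are independent solutions of one
second-order equation. So the minimizer has no zeros, and we write it as $|f|e^{i\vartheta}$. The phase
increment $\beta':=\vartheta(T)-\vartheta(0)$ is congruent to $\beta$ modulo $2\pi$, whence
$|\beta'|\ge\beta$. The function $|f|e^{i\pi\vartheta/\beta'}$ is antiperiodic, and its quotient in
\eqref{eq:ray} is at most $(\pi/\beta)^2$ times that of $f$. Therefore
$\omega^2\le(\pi/\beta)^2(E_T(\beta)+\omega^2)$, which is the upper bound.

For the lower bound, let $f_1$ be the multiple of $v_T'/\chi$ with $f_1(0)=-1$ and $f_1(T)=1$. Its
quotient equals $\omega^2$. Also $|f_1|\le1$, because $(\psi^2-t^2)/\chi^2$ increases with $\psi$. The
function $f:=\cos(\beta/2)+i\sin(\beta/2)f_1$ is admissible in \eqref{eq:ray} and satisfies
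$|f|\ge|f_1|$. Its quotient is thus at most $\omega^2\sin^2(\beta/2)$.
\end{proof}

\begin{lemma}\label{lem:gamma}
We have
\[
0.417<\frac14+\frac{4(\sqrt2-1)}{\pi^2}\le\gamma\le\frac{2\sqrt2}{3}-\frac14-\frac{4\sqrt2}{9\pi}<0.493 .
\]
\end{lemma}

\begin{proof}
Put $\mathcal J:=\int_\pi^\infty\omega\d T$. Integrating the square root of \eqref{eq:band} over
$\beta$, we obtain
\begin{equation}\label{eq:gammaJ}
\frac14+\frac{4\mathcal J}{\pi^3}\le\gamma\le\frac14+\frac{\mathcal J}{2\pi}.
\end{equation}
Fubini's theorem and the first integral in \eqref{eq:T} give $\int_0^1T\d t=\sqrt2\,\pi$ and
$\int_0^1tT\d t=4\sqrt2/3$. Hence
\[
\int_\pi^\infty t\d T=\int_0^1(T-\pi)\d t=(\sqrt2-1)\pi,\qquad
\int_\pi^\infty t^2\d T=\int_0^12t(T-\pi)\d t=\frac{8\sqrt2}{3}-\pi .
\]

We claim that $t\le\omega\le t(4-t)/3$. The first inequality follows from $t^4+2t^2\le3t^2$. The second
is equivalent to $t^2(4-t)^4+18(4-t)^2-243\ge0$. With $\tau:=1-t\in(0,1)$, the left-hand side equals
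\[
54\tau-63\tau^2+12\tau^3+31\tau^4+10\tau^5+\tau^6 .
\]
This is clearly nonnegative for $\tau\le6/7$. For $\tau\ge6/7$, we have $54\tau-63\tau^2\ge-9$ and
$31\tau^4>16$. The claim follows, and yields
\[
(\sqrt2-1)\pi\le\mathcal J\le\Big(\frac{4\sqrt2}{3}-1\Big)\pi-\frac{8\sqrt2}{9}.
\]
We conclude by substituting into \eqref{eq:gammaJ}.
\end{proof}

At distances of order $k$ from the origin, $u_k$ is locally a periodic array of parallel interfaces.

\begin{lemma}\label{lem:local}
Let $Z\in\R^2\setminus\{0\}$, $T:=\pi|Z|$ and $P_k=kZ+O(1)$. Every subsequence of $u_k^2(P_k+\cdot)$ has
a further subsequence that converges locally uniformly to $v_T^2(y)$, up to a rigid motion.
\end{lemma}

\begin{proof}
By elliptic estimates, a subsequence of $u_k(P_k+\cdot)$ converges locally to a solution $\bar u$. We may
assume that the nodal rays converge to parallel lines at mutual distance $T$, across which $\bar u$ is odd.
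After a rigid motion and a change of sign, $0\le\bar u\le1$ in $G:=\{0<y<T\}$. The function $U_G$ depends
only on $y$, so $\bar u\le U_G=v_T$. This proves the lemma if $T\le\pi$.

Now let $\pi<T'<T$. The sector $\Sigma$ contains the half-strip $\{x>T'\cot(\pi/k),\ 0<y<T'\}$, and
$|P_k|-T'\cot(\pi/k)\to\infty$. The maximal solution of a half-strip of width $T'$ is positive. By
\eqref{eq:mono} it is nondecreasing in $x$, so it tends to $v_{T'}$ as $x\to\infty$. Hence
$\bar u\ge v_{T'}$ for $0<y<T'$. Letting $T'\uparrow T$, we obtain $\bar u=v_T$.
\end{proof}

For an integer $s$, let $\Pi_s$ be the regular $2k$-gon whose intersection with $\Sigma^*$ is
$\Sigma^*\cap\{x<sk\}$. The next lemma shows that the exterior of $\Pi_s$ contributes little to the index.

\begin{lemma}\label{lem:exterior}
Let $s$ be large, and let $k$ be large depending on $s$. The form $\int|\nabla\eta|^2+W''(u_k)\eta^2$ on
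$\R^2\setminus\Pi_s$, with no boundary condition, has index at most $Ce^{-cs}k^2+Ck^{3/2}$.
\end{lemma}

\begin{proof}
By Neumann bracketing, it suffices to bound the index on $\Sigma^*\cap\{x>sk\}$ and to multiply by $2k$.
Let $N:=\lceil\sqrt k\,\rceil$. We split this region into the rectangles
\[
R_n:=(nk,(n+1)k)\times(-n,n),\qquad s\le n<N,
\]
the tail $\Theta:=\Sigma^*\cap\{x>Nk\}$, and a remainder. On the remainder $|y|\ge s$. There
$W''(u_k)>0$ by Lemma~\ref{lem:asym}, so it contributes nothing.

For large $k$ we have $Nk\ge X_k$. We use the Hardy substitution with $w$ on $\Theta$, keeping the
boundary terms. By Lemma~\ref{lem:barriers},
\[
\int_\Theta|\nabla\eta|^2+W''(u_k)\eta^2\ge-\int_{\Sigma^*\cap\{x=Nk\}}\frac{\partial_xw}{w}\,\eta^2\d y .
\]
Here $\partial_xw=\delta e^{-\delta x}(Mg'-1)\le\delta w$. Moreover, $\partial_xw\le0$ for $|y|\ge N-1$,
because $M\le Ck^2$ and $g'\le Ce^{-c\sqrt k}$ there. We may therefore discard $\Theta$, at the price of a
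Robin term with coefficient $\delta$ on the right side of $R_{N-1}$.

On $R_n$ we have $W''(u_k)\ge W''(g)-Ce^{-c_0n}$, and we separate variables. The operator
$-\mathrm d^2/\mathrm dy^2+W''(g)$ on $\R$ has the simple lowest eigenvalue $0$, with eigenfunction $g'$,
followed by a spectral gap. Its second Neumann eigenvalue on $(-n,n)$ is thus at least $c$ for large $n$.
The first is at least $-Ce^{-cn}$, as one sees by testing its eigenfunction against $g'$. Since
$\delta k$ is a constant, scaling shows that the eigenvalues in the $x$ variable are at least
$(j^2-C)/k^2$, $j=0,1,\dots$, with or without the Robin term. Hence $R_n$ contributes at most
$C+Cke^{-cn}$. The sum over $s\le n<N$ is at most $C\sqrt k+Cke^{-cs}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:weyl}]
We first record a crude bound. On a convex set of diameter $d$, a Schr\"odinger operator with potential
at least $-1$ has at most $C(1+d)^2$ nonpositive Neumann eigenvalues. Indeed, the unit grid cuts the set
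into convex pieces. On each piece, the second Neumann eigenvalue of $-\Delta$ is at least $\pi^2/2>1$, by
the Payne--Weinberger inequality \cite{PW}.

Let $N_T$ be the integrated density of states of $H_T$, and set
\[
\rho(T):=\frac1{2\pi}\int_\R N_T(-\lambda^2)\d\lambda .
\]
Consider $-\Delta+3v_T^2(y)-1$ on a square of side $\ell$, with $T$ fixed. The number of its negative
Dirichlet eigenvalues and the number of its nonpositive Neumann eigenvalues are both
$\rho(T)\ell^2+o(\ell^2)$ as $\ell\to\infty$. This holds uniformly in the position and orientation of the
square. For squares parallel to the axes, it follows by separation of variables. The general case follows
by bracketing with smaller such squares, using the crude bound on the boundary pieces.

For $T\le\pi$ we have $\rho(T)=1/(4\pi)$. For $T>\pi$, Lemma~\ref{lem:band} and the relation
$N_T(E_T(\beta))=\beta/(\pi T)$ give
\[
\rho(T)=\frac1{\pi^2T}\int_0^\pi\sqrt{-E_T(\beta)}\d\beta .
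\]
Therefore
\begin{equation}\label{eq:rho}
\int_{\R^2}\rho(\pi|Z|)\d Z=\frac2\pi\int_0^\infty\rho(T)\,T\d T=\gamma .
\end{equation}

Fix $s$ and $\ell$, and cut $\Pi_s$ by a square grid of side $\ell$. The incomplete cells are convex and
there are $O(k)$ of them, so their Neumann counts add up to $O(k)$. Let $n_k^D(Z)$ and $n_k^N(Z)$ be the
numbers of negative Dirichlet and Neumann eigenvalues of $L$ on the grid square containing $kZ$, divided
by $\ell^2$. These functions are bounded, uniformly in $k$ and $\ell\ge1$. Dirichlet--Neumann bracketing
and Lemma~\ref{lem:exterior} yield
\[
\int_{B_s}n_k^D\d Z-o(1)\le\frac{\ind(u_k)}{k^2}\le\int_{B_s}n_k^N\d Z+Ce^{-cs}+o(1)
\qquad\text{as }k\to\infty .
\]
By Lemma~\ref{lem:local} and the continuity of eigenvalues, both $\liminf_kn_k^D(Z)$ and
$\limsup_kn_k^N(Z)$ tend to $\rho(\pi|Z|)$ as $\ell\to\infty$, for every $Z\ne0$. We let $k\to\infty$
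using Fatou's lemma, then $\ell\to\infty$ using dominated convergence, and finally $s\to\infty$. By
\eqref{eq:rho}, $\ind(u_k)/k^2\to\gamma$. The bounds on $\gamma$ are those of Lemma~\ref{lem:gamma}.
\end{proof}

\subsection{Solutions without symmetry}
\label{sec:area}

Let $u$ be any $2k$-ended solution, with ends in the directions of the unit vectors $e_1,\dots,e_{2k}$.
By \cite{dPKP}, it approaches $\pm g$ exponentially fast along each end and $\pm1$ away from the ends. We
need only the following consequence, in which $\sigma:=\int_\R(g')^2$:
\begin{equation}\label{eq:ends}
2R\,W(u(R\,\cdot))\rightharpoonup\sigma\sum_{j=1}^{2k}\mathcal H^1|_{\R_+e_j}
\qquad\text{as measures, when }R\to\infty .
\end{equation}

\begin{theorem}\label{th:area}
There is an absolute constant $c>0$ such that every $2k$-ended solution of \eqref{AC} satisfies
\[
\ind(u)\ge c\sum_{i<j}|e_i\wedge e_j| .
\]
\end{theorem}

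For $u_k$ the sum is of order $k^2$, so Theorem~\ref{th:weyl} shows that the order of the bound is
attained. The convex potential in the proof is a known device; see \cite{Gui,Smy}.

\begin{proof}
By Modica's inequality \cite{Mod}, $D:=W(u)-\frac12|\nabla u|^2\ge0$. The function
$\zeta:=1-u^2\in(0,1]$ satisfies $L\zeta=-4D$. So \eqref{eq:hardy} gives
\[
Q[\zeta f]=\int\zeta^2|\nabla f|^2-4D\zeta f^2\le\int|\nabla f|^2-4D\zeta f^2
\qquad\text{for }f\in C_c^\infty(\R^2).
\]
By a theorem of Grigor'yan, Netrusov and Yau \cite{GNY}, if $V\ge0$ is continuous on $\R^2$, then the
form $\int|\nabla f|^2-Vf^2$ has index at least $\lfloor c\int V\rfloor$, with $c$ absolute. The index is
also at least $1$ when $V\not\equiv0$, by a logarithmic cut-off. Hence
\begin{equation}\label{eq:GNY}
\ind(u)\ge c\int_{\R^2}D\zeta .
\end{equation}

By \eqref{AC}, the rows of the symmetric matrix $\nabla u\otimes\nabla u+D\,\mathrm{Id}$ are curl-free.
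This matrix is therefore the Hessian of a convex function $\Phi$, which we normalize by $\Phi(0)=0$ and
$\nabla\Phi(0)=0$. We have
\begin{equation}\label{eq:Phi}
\Delta\Phi=2W(u),\qquad \det\nabla^2\Phi=D\big(D+|\nabla u|^2\big)\le2DW(u)\le\tfrac12D\zeta .
\end{equation}
By \eqref{eq:ends}, $\int_{B_R}\Delta\Phi=O(R)$, so the mean of $\Phi$ over $\partial B_R$ is $O(R)$. As
$\Phi$ is nonnegative and subharmonic, it grows at most linearly. Hence $\Phi(R\,\cdot)/R$ increases to
the support function of a compact convex set $K$, and the interior of $K$ lies in $\nabla\Phi(\R^2)$.

The Laplacian of this support function is the limit measure in \eqref{eq:ends}. This means that the
boundary of $K$ is made of segments of length $\sigma$ with outer normals $e_j$. Thus $K-K$ is a translate
of $\sum_j[0,\sigma e_j^\perp]$. Using the planar Rogers--Shephard inequality $|K-K|\le6|K|$ \cite{RoS},
the area formula and \eqref{eq:Phi}, we obtain
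\[
\sigma^2\sum_{i<j}|e_i\wedge e_j|=|K-K|\le6|K|\le6\int_{\R^2}\det\nabla^2\Phi\le3\int_{\R^2}D\zeta .
\]
Together with \eqref{eq:GNY}, this proves the theorem.
\end{proof}

\section{Conclusions}
\label{sec:conclusions}

The saddle solutions $u_k$ are nondegenerate for every $k$, so the local moduli theory of \cite{dPKP}
applies to all of them. The proof uses positivity of the second variation on two overlapping sectors and
the topology of the plane, and it needs no integrable structure. The Morse index, in contrast, depends on
the potential. It equals $k(k-1)/2$ for the sine-Gordon potential \cite{LW}, and for the standard potential
it is smaller by a quantity of order $k^2$.

We have not determined $\ind(u_k)$ for individual values of $k$, nor the dimension of the space of bounded
solutions of $L\varphi=0$. Theorem~\ref{th:area} gives little information when almost all the ends are
nearly parallel, and we leave the growth of the index in that regime open.

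\end{document}
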